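\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathds 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\title{The ground state energy of a charged Bose gas with hard cores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ bosons with charges $\pm1$ in $\R^3$, interacting via the Coulomb potential and a short-range repulsion of scattering length $a$, for instance a hard core of diameter $a$. In the limit $N\to\infty$, $a\to0$, with no relation between the two parameters, we prove that the ground state energy is given to leading order by a nonlinear Schr\"odinger functional with a focusing and a defocusing term. For $N\ll a^{-5/6}$ this is Dyson's $N^{7/5}$ law. For $N\gg a^{-5/6}$ the collapse stops: the energy per particle is $-c_*a^{-1/3}$ with an explicit $c_*\approx0.077$, and every approximate ground state is a liquid with an explicit density of order $a^{-4/3}$. In particular, Onsager's stability bound $-1/a$ is replaced by one with the optimal order and constant.
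\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1939 Onsager \cite{Ons} observed that $N$ hard spheres of diameter $a$ with charges $\pm1$ have Coulomb energy at least $-N/a$ (see also \cite{FR}). This bound ignores the kinetic energy and is void for point particles. For fermions, Dyson and Lenard \cite{DL} and Lieb and Thirring \cite{LT} showed that the Pauli principle can replace the hard core. Bosons have no such protection. Dyson \cite{Dy67} proved that point bosons of both charges collapse, with an energy below $-cN^{7/5}$, and he conjectured an asymptotic formula based on Foldy's theory of the one-component gas \cite{Fo}. The exponent was confirmed by Conlon, Lieb, and Yau \cite{CLY}, and the formula by Lieb and Solovej \cite{LS04} and Solovej \cite{So}. Thus charged bosons of positive size are stable, but their binding energy per particle diverges as the size tends to zero. These results do not say how fast it diverges, nor at which density the collapse is stopped.

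In this work we answer both questions, and we describe the whole crossover from Dyson's law to extensive behavior. The stable phase is a self-bound liquid, held together by a Bogoliubov correlation energy and supported by the short-range repulsion. In the quantum droplets predicted by Petrov \cite{Pe} the roles are reversed, since there the correlation energy is the repulsive term. For the stabilization of attractive Bose gases by three-body forces we refer to \cite{TV}.

\subsection{Model}
On the space of symmetric functions in $L^2((\R^3\times\{\pm1\})^N)$, with positions $x_i$ and charges $e_i$, we consider
\begin{equation}\label{eq:H}
H=T+W+V=\sum_{i=1}^N-\Delta_i+\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}+\sum_{i<j}v_a(x_i-x_j),
\end{equation}
where $v_a=a^{-2}v(\cdot/a)$ for $a>0$, and $v_0=0$. We assume that the fixed potential $v:\R^3\to[0,\infty]$ is measurable, even, compactly supported, and that for some $c_0>0$
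\begin{equation}\label{eq:core}
v(x)\ge c_0\quad\text{for }|x|\le c_0 .
\end{equation}
It need not be radial. We normalize it by $b(v)=8\pi$, where
\[
b(w)=\inf_{\omega\in\dot H^1(\R^3)}\int_{\R^3}\big(2|\nabla\omega|^2+w|1-\omega|^2\big).
\]
Then $v_a$ has scattering length $a$. Hard spheres of diameter $a$ correspond to $v=\infty$ on the unit ball and $v=0$ elsewhere. The ground state energy $E(N,a)$ is the infimum of $\av{\Psi,H\Psi}$ over normalized symmetric $\Psi\in H^1$ with $\av{\Psi,V\Psi}<\infty$.

Let us derive the expected answer. Put
\[
G(t,g)=t+g-\sqrt{t^2+2tg}\qquad(t>0,\ g\ge0).
\]
In Bogoliubov's approximation, the charge fluctuations of a neutral gas of density $\rho$ have the energy density
\begin{equation}\label{eq:Foldy}
-\frac12\int_{\R^3}G\Big(k^2,\frac{4\pi\rho}{k^2}\Big)\frac{\dd k}{(2\pi)^3}=-I_0\rho^{5/4},
\end{equation}
where
\[
I_0=\frac{\sqrt2}{\pi^{3/4}}\int_0^\infty\Big(1+x^4-x^2\sqrt{x^4+2}\Big)\dd x\approx0.483 .
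\]
(The constant in \cite{LS04} is larger by a factor $2^{1/4}$, because the kinetic energy there is $-\frac12\Delta$.) A dilute repulsive gas has the energy density $4\pi a\rho^2$ \cite{Dy57,LY}. Adding the two terms, we are led to
\[
\cE_a(\Phi)=\int_{\R^3}\Big(|\nabla\Phi|^2-I_0|\Phi|^{5/2}+4\pi a|\Phi|^4\Big),\qquad e(\gamma)=\inf_{\|\varphi\|_2\le1}\cE_\gamma(\varphi).
\]
The substitution $\Phi(x)=N^{4/5}\varphi(N^{1/5}x)$ gives
\begin{equation}\label{eq:scaling}
\inf_{\|\Phi\|_2^2\le N}\cE_a(\Phi)=N^{7/5}e(aN^{6/5}).
\end{equation}
The function $e$ is finite on $[0,\infty)$ by the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
\int|\Phi|^{5/2}\le C\|\Phi\|_2^{7/4}\|\nabla\Phi\|_2^{3/4},
\end{equation}
and it is negative by dilation. Being an infimum of nondecreasing affine functions, it is continuous.

The local energy per particle $4\pi a\rho-I_0\rho^{1/4}$ has the minimum $-c_*a^{-1/3}$, attained at $\rho=\rho_*$, where
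\begin{equation}\label{eq:star}
\rho_*=\Big(\frac{I_0}{16\pi a}\Big)^{4/3},\qquad c_*=\frac34I_0\Big(\frac{I_0}{16\pi}\Big)^{1/3}\approx0.077 .
\end{equation}
Hence $e(\gamma)\ge-c_*\gamma^{-1/3}$. A smoothed step function of height $\sqrt{\rho_*}$, with $a=\gamma$ in \eqref{eq:star}, has gradient energy $O(\gamma^{-8/9})$. Therefore
\begin{equation}\label{eq:large}
\lim_{\gamma\to\infty}\gamma^{1/3}e(\gamma)=-c_* .
\end{equation}

\subsection{Main results}
Our first result shows that \eqref{eq:scaling} is the true energy in all regimes.

\begin{theorem}[Ground state energy]\label{thm:1}
Let $N\to\infty$ and $a\to0$ in an arbitrary way, the value $a=0$ being allowed. Then
\begin{equation}\label{eq:main}
\frac{E(N,a)}{N^{7/5}e(aN^{6/5})}\to1 .
\end{equation}
In particular:
\begin{itemize}
\item[(i)] if $aN^{6/5}\to\gamma\in[0,\infty)$, then $N^{-7/5}E(N,a)\to e(\gamma)$;
\item[(ii)] if $aN^{6/5}\to\infty$, then $a^{1/3}N^{-1}E(N,a)\to-c_*$.
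\end{itemize}
\end{theorem}

By \eqref{eq:large} and a subsequence argument, (i) and (ii) together are equivalent to \eqref{eq:main}. Since there is no upper restriction on $N$, the thermodynamic limit may be taken first.

\begin{corollary}[Optimal stability constant]\label{cor:1}
For small $a>0$, the limit $e_\infty(a)=\lim_{N}E(N,a)/N$ exists, is finite, and equals $\inf_NE(N,a)/N$. Moreover,
\[
\lim_{a\to0}a^{1/3}e_\infty(a)=-c_* .
\]
\end{corollary}

Our second result describes the states in case (ii). For a configuration of particles, let
\[
\rho_r(z)=r^{-3}\,\#\big\{i:x_i\in z+[-r/2,r/2]^3\big\}
\]
be the density measured in a cube of side $r$. Note that $\int\rho_r=N$.

\begin{theorem}[Saturation of the density]\label{thm:2}
Let $a\to0$ and $aN^{6/5}\to\infty$, and let $\Psi$ be normalized states with $\av{\Psi,H\Psi}/E(N,a)\to1$. If $a^{4/9}\ll r\ll a^{1/6}$, then for every $\eps>0$
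\[
\frac1N\Big\langle\Psi,\int_{\R^3}\rho_r(z)\,\1\big(|\rho_r(z)-\rho_*|>\eps\rho_*\big)\dd z\ \Psi\Big\rangle\to0 .
\]
\end{theorem}

Thus all but $o(N)$ particles lie in a region of volume $(1+o(1))N/\rho_*$ where the density is close to $\rho_*$. The length $a^{4/9}$ is the mean distance between particles, and $a^{1/6}$ is the healing length.

\begin{remark}[Comparison with earlier results]
For hard spheres, \cite{Ons} and \cite{LS04} give the lower bounds $-N/a$ and $(e(0)+o(1))N^{7/5}$. To our knowledge, not even the order of magnitude of $e_\infty(a)$ had been determined. The case $a=0$ of Theorem~\ref{thm:1} is the theorem of Lieb and Solovej. Our proof does not use it, and so gives a new and shorter proof of their lower bound. We do not treat unequal masses, and we do not estimate the rate of convergence.
\end{remark}

\begin{remark}[The condition at the origin]
Assumption \eqref{eq:core} cannot simply be dropped. If $v$ vanishes near the origin, then for fixed $a$ and large $N$ a collapsed state of diameter $O(N^{-1/5})$ does not feel $v_a$, and $e_\infty(a)=-\infty$.
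\end{remark}

\begin{remark}[Neutral systems]\label{rem:neutral}
Theorem~\ref{thm:1} remains true if $N$ is even and we require $\sum_ie_i=0$. This is explained at the end of Section~\ref{sec:upper}.
\end{remark}

\subsection{Ingredients of the proof}
The natural length is
\begin{equation}\label{eq:ell}
\ell=\max\{N^{-2/5},a^{1/3}\}.
\end{equation}
The density is of order $\ell^{-4}$, the charges are correlated at distances of order $\ell$, and the energy is of order $N/\ell$. The limit in Theorem~\ref{thm:1} is exactly $\ell\to0$.

\medskip\noindent\emph{Lower bound.}
Each of the three terms of $\cE_a$ requires the full kinetic energy, but in a different range of momenta. A splitting into two ranges is already central in \cite{LS04}.

\medskip
\textbf{Step 1: Wave packets.} We write $T$ and $W$ exactly as integrals over one family of wave packets, which are plane waves restricted to cubes of all sizes, positions, and orientations. This is a form of Calder\'on's reproducing formula. Related decompositions of the Coulomb potential appear in \cite{FL,CLY}. The Hamiltonian of one packet is bounded from below by its Bogoliubov energy, with an error that is \emph{linear} in the number of excited particles. This follows from two applications of the uncertainty principle (compare \cite{PS}). The error can be integrated over all short scales, so that the a priori condensation estimates and the localization of large matrices used in \cite{LS01,LS04} are not needed.

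\medskip
\textbf{Step 2: Dyson's lemma at all scales.} The repulsion is converted into a function of the local particle numbers by Dyson's lemma \cite{Dy57,LY}, using only high momenta as in \cite{LSS}. From Nam, Ricaud, and Triay \cite{NRT} we take the version for non-radial potentials, the removal of the low momenta by the Cauchy--Schwarz inequality, and the device of lowering the number of interacting particles so that the lemma can be applied at longer scales. At scale $r$ we work with groups of at most $O(r/a)$ particles. The resulting bounds, which are akin to the local exclusion estimates of \cite{LPS}, show that the Coulomb energy at distances $\ll\ell$ is negligible.

\medskip
\textbf{Step 3: Conditioning.} We are left with the low-momentum kinetic energy and nonlinear functions of the particle numbers in cubes. We condition on the positions of half of the particles. By the bosonic symmetry, the conditional density of the other half predicts these numbers up to a negligible error, and this yields the one-body functional. Conditioning on some of the particles is familiar from information-theoretic de Finetti theorems \cite{BH}.

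\medskip\noindent\emph{Upper bound.}
In case (i) we use a Bogoliubov state of the form introduced by Solovej \cite{So}, multiplied by a short-range factor that involves only the most strongly correlated pair. Case (ii) follows by placing many such droplets far apart.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:packets} contains the wave packet bounds and Section~\ref{sec:dyson} the Dyson lemmas. The reduction to a one-body problem is done in Section~\ref{sec:reduction}. The lower and upper bounds are completed in Sections~\ref{sec:lower} and~\ref{sec:upper}, and Theorem~\ref{thm:2} is proved in Section~\ref{sec:density}.

\medskip\noindent\textbf{Notation.}
We write $p=-i\nabla$, $\hat f(p)=\int f(x)e^{-ip\cdot x}\dd x$, and $\av A=\av{\Psi,A\Psi}$. Operator inequalities are meant as quadratic forms. Unless stated otherwise, constants depend only on $v$ and on the parameters shown as subscripts.

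\section{Wave packets}\label{sec:packets}

\subsection{Decomposition of the Hamiltonian}
Let $K\ge1$ be an integer, $k=2\pi K(1,1,1)$, and
\[
u(x)=e^{ik\cdot x}\,\1_{[-1/2,1/2]^3}(x).
\]
Then $\int u=\int u^2=0$. With the probability measure $\dd\mu(p)=(2\pi)^{-3}|\hat u(p)|^2\dd p$, define
\[
m_j=\int|p|^{-j}\dd\mu(p),\qquad\tau=\frac1{4\pi^2m_5},\qquad\kappa=\frac1{\pi m_1},\qquad I_K=\Big(\frac{m_5}{m_1^5}\Big)^{1/4}I_0 .
\]

\begin{lemma}\label{lem:IK}
The moments $m_1,m_5$ are finite, $I_K\ge I_0$, and $I_K\to I_0$ as $K\to\infty$.
\end{lemma}

\begin{proof}
We have $|\hat u(p)|=\prod_{j=1}^32|\sin(p_j/2)|/|p_j-2\pi K|$. For $|p|\le\pi K$ this is at most $CK^{-3}\min\{1,|p|^3\}$. Hence this region contributes $O(K^{-4})$ to $m_1$ and $O(K^{-6})$ to $m_5$. In the complement, $|k|/|p|\le2\sqrt3$. Since $\mu$ is the translate by $k$ of a fixed probability measure, dominated convergence gives $|k|^jm_j\to1$ for $j=1,5$. Finally, $m_5\ge m_1^5$ by Jensen's inequality.
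\end{proof}

For $\alpha=(r,z,O)\in(0,\infty)\times\R^3\times SO(3)$, let
\[
B_\alpha=z+rO[-\tfrac12,\tfrac12]^3,\qquad u_\alpha(x)=u\big(r^{-1}O^{-1}(x-z)\big),\qquad\dd\alpha=r^{-4}\dd r\dd z\dd O,
\]
where $\dd O$ is the normalized Haar measure. Let $\Pi_\alpha$ be the orthogonal projection in $L^2(\R^3)$ onto the span of $u_\alpha$ and $\overline{u_\alpha}$, and put
\[
n_\alpha=\sum_i\1_{B_\alpha}(x_i),\qquad\sigma_\alpha=\sum_ie_iu_\alpha(x_i).
\]
The kinetic and Coulomb energies between two scales $0\le r_1<r_2\le\infty$ are
\[
T_{r_1,r_2}=\int_{r_1<r<r_2}\frac\tau{r^2}\sum_i(\Pi_\alpha)_i\dd\alpha,\qquad W_{r_1,r_2}=\int_{r_1<r<r_2}\frac\kappa r\big(|\sigma_\alpha|^2-n_\alpha\big)\dd\alpha .
\]

\begin{lemma}[Decomposition]\label{lem:dec}
We have $T=T_{0,\infty}$ and $W=W_{0,\infty}$. There is a continuous nondecreasing function $\theta$, depending on $K$, with $\theta(0)=0$ and $\theta(\infty)=1$, such that for all $L>0$
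\begin{equation}\label{eq:theta}
T_{0,L}=\sum_ip_i^2\,\theta(L|p_i|).
\end{equation}
Moreover, for $L>0$ and $t\ge0$,
\begin{equation}\label{eq:IR}
W_{L,\infty}\ge-\frac{\kappa N}L,\qquad\int_0^\infty G\big(\tau r^{-2},\kappa r^2t\big)\frac{\dd r}{r^4}=I_Kt^{5/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h(s)$ be the mean of $|\hat u|^2$ over the sphere of radius $s$. The functions $u_\alpha$ and $\overline{u_\alpha}$ are orthogonal and have squared norm $r^3$. Hence $\iint\Pi_\alpha\dd z\dd O$ is the Fourier multiplier $2r^3h(r|p|)$. This gives \eqref{eq:theta} with $\theta(s)=2\tau\int_0^sy^{-3}h(y)\dd y$, and $\theta(\infty)=4\pi^2\tau m_5=1$.

Similarly,
\[
\iint u_\alpha(x)\overline{u_\alpha(y)}\dd z\dd O=r^3w\Big(\frac{|x-y|}r\Big),\qquad w(s)=\int\frac{\sin(s|p|)}{s|p|}\dd\mu(p).
\]
The function $w$ is bounded, vanishes for $s>\sqrt3$, and satisfies $\int_0^\infty w=\pi m_1/2$. Therefore
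\[
\int\frac\kappa r\,u_\alpha(x)\overline{u_\alpha(y)}\dd\alpha=\frac{\kappa\pi m_1}{2|x-y|}=\frac1{2|x-y|}.
\]
The integral of the absolute value is at most $C_K/|x-y|$. Since $|\sigma_\alpha|^2-n_\alpha=\sum_{i\ne j}e_ie_ju_\alpha(x_i)\overline{u_\alpha(x_j)}$, we get $W=W_{0,\infty}$.

The first part of \eqref{eq:IR} follows from $|\sigma_\alpha|^2\ge0$ and $\int n_\alpha\dd z=Nr^3$. In the second part, the substitution $r=(\tau/\kappa t)^{1/4}x^{-1}$ gives
\[
(\kappa t)^{5/4}\tau^{-1/4}\int_0^\infty\Big(1+x^4-x^2\sqrt{x^4+2}\Big)\dd x=I_Kt^{5/4}.\qedhere
\]
\end{proof}

\subsection{The energy of one packet}
Let $P_\alpha$ be the projection onto the span of $\1_{B_\alpha}$, and let $Q_\alpha=\1_{B_\alpha}-P_\alpha$. Note that $\Pi_\alpha\le Q_\alpha$.

\begin{lemma}[One packet]\label{lem:packet}
For all $\alpha$ and all $t,g>0$,
\[
t\sum_i(\Pi_\alpha)_i+g\big(|\sigma_\alpha|^2-n_\alpha\big)\ge-\1(n_\alpha\ge2)\,G(t,gn_\alpha)-\frac32g\sum_i(Q_\alpha)_i .
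\]
\end{lemma}

\begin{proof}
We drop the index $\alpha$ and work on the full tensor product. All operators below commute with every $\1_B(x_i)$, so we may fix the set of particles lying in $B$. Their number $n$ is then a constant. For $n\le1$ we have $|\sigma|^2=n$ and the claim is trivial, so let $n\ge2$.

Write $n_\Pi=\sum_i\Pi_i$ and $n_Q=\sum_iQ_i$. Define
\[
A_+=\sum_ie_i(P\bar u)_i,\qquad A_-=\sum_ie_i(Pu)_i,\qquad S=A_+^*+A_-,\qquad D=A_+^*-A_-,
\]
and $Z=\sum_i(2P-\Pi)_i$. Using $e_i^2=1$, $|u|^2=\1_B$, $PuP=0$, and $\Pi=uP\bar u+\bar uPu$, we find $[A_+,A_-]=0$ and
\begin{equation}\label{eq:comm}
[\sigma^*,D]=[S^*,D]=[A_+,A_+^*]+[A_-,A_-^*]=Z .
\end{equation}
For an operator $X$, write $\{X\}=\frac12(X^*X+XX^*)$. If $[X^*,D]=Z$ and $s\in\R$, then expanding
\[
(X-sD)^*(X-sD)+(X+sD)(X+sD)^*\ge0
\]
gives
\begin{equation}\label{eq:unc}
\{X\}\ge sZ-s^2\{D\}.
\end{equation}
By the Cauchy--Schwarz inequality, $A_+^*A_++A_-^*A_-\le n\,n_\Pi$. Together with \eqref{eq:comm}, and \eqref{eq:unc} for $X=S$, this yields
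\[
2n\,n_\Pi\ge\{S\}+\{D\}-Z\ge(1-s^2)\{D\}-(1-s)Z .
\]
We multiply this by $t/2n$ and add $g$ times \eqref{eq:unc} for $X=\sigma$. The terms containing $\{D\}$ cancel if $s=\sqrt{t/(t+2gn)}$, and we obtain
\[
t\,n_\Pi+g|\sigma|^2\ge\frac{\sqrt{t^2+2tgn}-t}{2n}\,Z .
\]
The coefficient of $Z$ lies in $[0,g/2]$, and $Z=2n-2n_Q-n_\Pi\ge2n-3n_Q$. The claim follows by subtracting $gn$.
\end{proof}

\begin{corollary}\label{cor:coulomb}
For $0<\eps\le1$ and $0\le r_1<r_2<\infty$,
\[
\eps T_{r_1,r_2}+W_{r_1,r_2}\ge-\int_{r_1<r<r_2}\1(n_\alpha\ge2)\,G\Big(\frac{\eps\tau}{r^2},\frac{\kappa n_\alpha}r\Big)\dd\alpha-\kappa r_2T .
\]
\end{corollary}

\begin{proof}
Integrate Lemma~\ref{lem:packet} with $t=\eps\tau/r^2$ and $g=\kappa/r$. Poincar\'e's inequality gives $Q_\alpha\le\pi^{-2}r^2\,p\1_{B_\alpha}p$. Hence $\int_{r<r_2}r^{-1}Q_\alpha\dd\alpha\le\pi^{-2}r_2\,p^2$.
\end{proof}

We will also use the elementary bounds
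\begin{equation}\label{eq:G}
0\le G(t,g)\le\min\Big\{g,\frac{g^2}{2t}\Big\},\qquad0\le\partial_gG\le1,\qquad0\le\partial_g^2G\le\frac1t .
\end{equation}

\section{Dyson lemmas}\label{sec:dyson}

\subsection{Many-body Dyson lemma}
We use the following result from \cite[Section~3.1]{NRT}, stated here in dimension three.

\begin{theorem}[Dyson lemma for non-radial potentials \cite{NRT}]\label{thm:NRT}
Let $0\le w\in L^\infty(\R^3)$ be supported in $\{|x|\le R_0\}$. Let $U\ge0$ be continuous, radial, and supported in $\{R_1\le|x|\le R_2\}$, with $\int U=1$. Then, with a universal constant $C$,
\[
2p\,\1_{\{|x|\le R_2\}}\,p+w\ge b(w)\big(1-CR_0/R_1\big)U .
\]
\end{theorem}

We apply it to $w=\min\{v_a,j\}$ and let $j\to\infty$. We have $b(\min\{v_a,j\})\to b(v_a)=8\pi a$. Indeed, minimizers for the truncated problems are bounded in $\dot H^1$, and by lower semicontinuity and monotone convergence any weak limit has $v_a$-energy at most $\lim_jb(\min\{v_a,j\})$. Fix $U$ as above with $R_1=1/2$ and $R_2=1$, and put $U_R=R^{-3}U(\cdot/R)$. If $a/R$ is small enough, we obtain
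\begin{equation}\label{eq:dyson}
\int_{|x|<R}\Big(|\nabla\psi|^2+\frac12v_a|\psi|^2\Big)\ge4\pi a\Big(1-\frac{Ca}R\Big)\int U_R|\psi|^2 .
\end{equation}

Fix also a bounded radial function $\zeta\ge0$, supported in the unit ball, with $\int\zeta=1$ and $0\le\hat\zeta\le1$. For example, take the convolution square of the normalized indicator function of $\{|x|\le1/2\}$.

\begin{lemma}[Many-body Dyson lemma]\label{lem:dyson}
There are constants $\delta_0\in(0,1)$ and $C$ with the following property. Let $0<\delta\le\delta_0$, let $M\ge2$ be an integer, and assume $0<aM\le\delta^5L$. Then for every $O\in SO(3)$, writing $n_z=n_{(L,z,O)}$,
\[
\sum_ip_i^2\big(1-\hat\zeta(Lp_i)\big)^2+V+C\delta(T+V)\ge\frac{4\pi a}{L^6}\int n_z\big(\min\{n_z,M\}-1\big)\dd z .
\]
\end{lemma}

\begin{proof}
Fix a tiling of $\R^3$ by cubes of side $L$ and orientation $O$. Put $R=\delta LM^{-1/3}$, so that $a/R\le\delta^4$. We divide the particles in each cube into groups. If the cube contains at most $M$ particles, they form one group. Otherwise we form groups with sizes in $[M,2M)$, by a rule that depends only on the labels of the particles in the cube.

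\medskip\noindent\textbf{Step 1: One group.}
Fix the assignment of the particles to the cubes, and a group $\cG$ of $m\ge2$ particles in a cube $B$. Given $i\in\cG$, call $j\in\cG\setminus\{i\}$ \emph{good} if $x_j$ has distance at least $R$ from $\partial B$ and at least $2R$ from every $x_l$ with $l\in\cG\setminus\{i,j\}$. The number $g_i$ of good indices does not depend on $x_i$. The balls of radius $R$ around the good particles are disjoint and contained in $B$. Call their union $\Omega_i$.

Let $\psi$ be the wave function, regarded as a function of $x_i\in B$. By \eqref{eq:dyson},
\[
\int_{\Omega_i}|\nabla\psi|^2+\frac12\sum_{j\in\cG\setminus\{i\}}\int_Bv_a(\cdot-x_j)|\psi|^2\ge(1-C\delta)\int_BA|\psi|^2,
\]
where $A=4\pi a\sum_{j\text{ good}}U_R(\cdot-x_j)$. We have $0\le A\le CaR^{-3}$, and the mean of $A$ over $B$ is $4\pi ag_iL^{-3}$. We split $\psi$ into its mean and a remainder, and apply the Cauchy--Schwarz and Poincar\'e inequalities:
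\[
\int_BA|\psi|^2\ge(1-\delta)\frac{4\pi ag_i}{L^3}\int_B|\psi|^2-\frac{CaL^2}{\delta R^3}\int_B|\nabla\psi|^2 .
\]
Here $aL^2/(\delta R^3)=\delta^{-4}aM/L\le\delta$.

To estimate $g_i$, let $Z_j\subset B$ be the set of points within distance $R$ of $\partial B$, or within distance $2R$ of some $x_l$ with $l\in\cG\setminus\{j\}$. Then $g_i\ge m-1-\sum_{j\in\cG}\1_{Z_j}(x_j)$. The set $Z_j$ does not depend on $x_j$, and $|Z_j|\le C(RL^2+MR^3)\le C\delta L^3$. The same splitting, now in the variable $x_j$, gives
\[
\int_{Z_j}|\psi|^2\le C\delta\int_B|\psi|^2+2L^2\int_B|\nabla\psi|^2 .
\]
Since $am/L\le2\delta^5$ and $m^2\le2m(m-1)$, summing over $i\in\cG$ gives the form inequality on $B^m$
\begin{equation}\label{eq:group}
\sum_{i\in\cG}p_i(\1_{\Omega_i}+C\delta)p_i+\sum_{\substack{i,j\in\cG\\i<j}}v_a(x_i-x_j)\ge(1-C\delta)\frac{4\pi a}{L^3}m(m-1).
\end{equation}
It holds trivially for $m=1$.

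\medskip\noindent\textbf{Step 2: Summation.}
In a cube with $n$ particles, the sum of $m(m-1)$ over the groups is at least $n(\min\{n,M\}-1)$. We sum \eqref{eq:group} over all groups and all assignments, and use $v\ge0$ for pairs in different groups.

Fix all particles except the $i$-th, and let $\Omega\subset\R^3$ be the union over the cubes $B$ of the sets $\Omega_i$ obtained for $x_i\in B$. Each cube meets $\Omega$ in a volume at most $CMR^3=C\delta^3L^3$. With $\zeta_L=L^{-3}\zeta(\cdot/L)$ we thus have $\|\zeta_L*\1_\Omega\|_\infty\le C\delta^3$. Since $|\zeta_L*\nabla\psi|^2\le\zeta_L*|\nabla\psi|^2$, it follows that
\[
\|\1_\Omega\nabla\psi\|_2\le\|(1-\hat\zeta(Lp))\nabla\psi\|_2+C\delta^{3/2}\|\nabla\psi\|_2 .
\]
Hence $p\1_\Omega p\le p^2(1-\hat\zeta(Lp))^2+C\delta p^2$. We conclude by dividing by $1-C\delta$ and averaging over the translations of the tiling.
\end{proof}

\subsection{Short distances}
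Lemma~\ref{lem:dyson} applies at all scales $L\ge C_1a$, where $C_1=2\delta_0^{-5}$. Below this scale we use \eqref{eq:core}. Let $d_i=\min_{j\ne i}|x_i-x_j|$.

\begin{lemma}[Close pairs]\label{lem:close}
For $a>0$ we have $\sum_id_i^{-1}\1(d_i\le2C_1a)\le Ca(T+V)$.
\end{lemma}

\begin{proof}
By scaling we may take $a=1$. Fix all particles except the $i$-th. Choose a maximal $c_0/4$-separated subset of their positions, and assign each $x_j$ to a point $y$ of this subset with $|x_j-y|\le c_0/4$. Let $q_y\ge1$ be the number of particles assigned to $y$, and let $w_y(x)$ be the maximum of $|x-x_j|^{-1}$ over these particles. Put $B_y=B(y,2C_1+c_0)$ and $B_y'=B(y,c_0/2)$. The balls $B_y$ have bounded overlap, and
\[
d_i^{-1}\1(d_i\le2C_1)\le\sum_y(\1_{B_y}w_y)(x_i).
\]
We have $\|w_y\|_{L^{5/2}(B_y')}\le Cq_y^{2/5}$. By the H\"older, Gagliardo--Nirenberg, and Young inequalities, with all norms taken on $B_y'$,
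\[
\int_{B_y'}w_y|\psi|^2\le Cq_y^{2/5}\|\psi\|_{2}^{4/5}\|\psi\|_{H^1}^{6/5}\le C\int_{B_y'}\big(q_y|\psi|^2+|\nabla\psi|^2\big).
\]
Outside $B_y'$ we have $w_y\le4/c_0$, and Poincar\'e's inequality gives
\[
\int_{B_y}|\psi|^2\le C\int_{B_y'}|\psi|^2+C\int_{B_y}|\nabla\psi|^2 .
\]
On $B_y'$, the particles assigned to $y$ produce a potential of at least $c_0q_y$ by \eqref{eq:core}. Summing over $y$ and then over $i$ proves the claim.
\end{proof}

\begin{lemma}[Short-range Coulomb energy]\label{lem:UV}
Let $\ell\le1$ be given by \eqref{eq:ell}. For all $\eps,\eta\in(0,1]$,
\[
W_{0,\eta\ell}\ge-\eps T-C_K\eps^{-1}(\eta+\ell)(T+V).
\]
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:coulomb} and \eqref{eq:G}, it suffices to prove that
\begin{equation}\label{eq:X}
\int_0^{\eta\ell}X_r\frac{\dd r}r\le C(\eta+\ell)(T+V),\quad\text{where}\quad X_r=\frac1{r^3}\iint n_\alpha\min\Big\{n_\alpha-1,\frac1r\Big\}\dd z\dd O .
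\end{equation}
With $\nu_i(r)=\#\{j\ne i:|x_i-x_j|\le2r\}$ we have
\begin{equation}\label{eq:X2}
X_r\le\sum_i\min\{\nu_i(r),r^{-1}\}.
\end{equation}

\emph{Case $\ell=N^{-2/5}$.} As a function of $x_i$, $\nu_i(r)^{2/3}$ has $L^{3/2}$-norm at most $CN^{2/3}r^2$. By Sobolev's inequality, $\nu_i(r)^{2/3}\le CN^{2/3}r^2p_i^2$. Since $\min\{\nu,r^{-1}\}\le\nu^{2/3}r^{-1/3}$, we get $X_r\le CN^{2/3}r^{5/3}T$. The integral in \eqref{eq:X} is then at most $C\eta^{5/3}T$.

\emph{Case $\ell=a^{1/3}$.} By \eqref{eq:X2} and Lemma~\ref{lem:close},
\[
\int_0^{C_1a}X_r\frac{\dd r}r\le\sum_i\int_0^{C_1a}\1(d_i\le2r)\frac{\dd r}{r^2}\le Ca(T+V).
\]
For $r\ge C_1a$ we take $M=\lfloor\delta_0^5r/a\rfloor\ge2$. For $n\ge1$,
\[
\min\{n-1,r^{-1}\}\le C(1+ar^{-2})\big(\min\{n,M\}-1\big).
\]
Lemma~\ref{lem:dyson} with $L=r$ and $\delta=\delta_0$ therefore gives $X_r\le C(r^3/a+r)(T+V)$. Altogether, the integral in \eqref{eq:X} is at most $C(a+\eta^3+\eta\ell)(T+V)$, and $a\le\ell$.
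\end{proof}

\begin{corollary}[A priori bound]\label{cor:apriori}
If $\ell$ is small enough, then $H\ge\frac12(T+V)-CN/\ell$.
\end{corollary}

\begin{proof}
Use Lemma~\ref{lem:UV} with $K=1$, $\eps=1/4$, and a small fixed $\eta$. Bound $W_{\eta\ell,\infty}$ by \eqref{eq:IR}.
\end{proof}

\section{Reduction to a one-body problem}\label{sec:reduction}

\subsection{Conditional density}
Let $\Psi$ be a normalized symmetric state with finite kinetic energy, and $N\ge2$. We regard the positions and charges as random variables with law $|\Psi|^2$, and write $\E$ for the expectation. Let $N'=\lfloor N/2\rfloor$ and $Y=(x_1,\dots,x_{N'})$. We define $\varrho_Y$ as $2N'$ times the conditional probability density of $x_{N'+1}$ given $Y$. Thus $\varrho_Y$ is a random function on $\R^3$ with $\int\varrho_Y\le N$.

For $\lambda\ge0$ put $t_\lambda(p)=p^2/(1+\lambda^2p^2)$. We have the Hoffmann-Ostenhof inequality \cite{HO} in the form
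\begin{equation}\label{eq:HO}
\E\av{\sqrt{\varrho_Y},t_\lambda(p)\sqrt{\varrho_Y}}\le\Big\langle\sum_it_\lambda(p_i)\Big\rangle .
\end{equation}
Indeed, for $\lambda>0$ the form of $t_\lambda(p)$ is $\iint j_\lambda(x-y)|\psi(x)-\psi(y)|^2\dd x\dd y$, where $j_\lambda\ge0$ is a Yukawa kernel. By the triangle inequality, it decreases when $\Psi$ is replaced by its $L^2$-norm in all variables other than $Y$ and $x_{N'+1}$. This gives \eqref{eq:HO}, and the case $\lambda=0$ follows by monotone convergence.

\begin{lemma}[Replacement of the particle numbers]\label{lem:sample}
Let $F\in C^1([0,\infty))$ with $F(0)=0$, and let $F'$ be bounded and Lipschitz. For all $r>0$ and $O\in SO(3)$,
\begin{multline*}
\Big|\Big\langle\int F\big(r^{-3}n_{(r,z,O)}\big)\dd z\Big\rangle-\E\int F(\varrho_Y(x))\dd x\Big|\\
\le5\|F''\|_\infty Nr^{-3}+\|F'\|_\infty\Big(1+2r\sqrt{N\av T}\Big).
\end{multline*}
\end{lemma}

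\begin{proof}
If $N$ is odd, we discard the last particle. This changes the first term by at most $\|F'\|_\infty$.

Fix $B=B_{(r,z,O)}$. Let $m$ and $m'$ be the numbers of particles in $B$ with labels in $\{1,\dots,N'\}$ and in $\{N'+1,\dots,2N'\}$. Put $n=m+m'$ and $\bar m=\E[m'|Y]=\frac12\int_B\varrho_Y$. By the symmetry of $\Psi$, the pairs $(m,m')$ and $(m',m)$ have the same law, and
\[
\E(m-m')^2=2N'\,\E\big[\1_B(x_1)-\1_B(x_1)\1_B(x_2)\big]\le\E n .
\]
Since $m$ is a function of $Y$, we also have $\E(\bar m-m)^2\le\E n$.

Let $\Lambda(t)=F(r^{-3}t)$ and $\beta=r^{-6}\|F''\|_\infty$. Expanding around $n$ and using $\E[\Lambda'(n)(m-m')]=0$, we get
\[
|\E\Lambda(2m)-\E\Lambda(n)|\le\tfrac12\beta\,\E n .
\]
Next we expand $\Lambda(2\bar m)$ around $2m$. The expected remainder is at most $2\beta\,\E n$ in absolute value. The linear term has the expectation
\[
2\E\big[\Lambda'(2m)(m'-m)\big]=\E\big[(\Lambda'(2m)-\Lambda'(2m'))(m'-m)\big],
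\]
which is also bounded by $2\beta\,\E n$. Hence $|\E\Lambda(n)-\E\Lambda(2\bar m)|\le5\beta\,\E n$.

We integrate over $z$ and use $\int\E n\dd z\le Nr^3$. It remains to replace the cube average of $\varrho_Y$ by $\varrho_Y$. Their distance in $L^1$ is at most
\[
r\|\nabla\varrho_Y\|_1\le2r\sqrt N\|\nabla\sqrt{\varrho_Y}\|_2,
\]
and we conclude by \eqref{eq:HO} with $\lambda=0$.
\end{proof}

\subsection{The truncated functional}
For $K\ge1$ and $0<\eta<1$, define
\begin{equation}\label{eq:F}
\rho_1=\Big(\frac\kappa{I_K\eta\ell}\Big)^4,\qquad F_{K,\eta}(t)=4\pi a\,t\min\{t,\rho_1\}-I_K\,t\min\{t,\rho_1\}^{1/4}.
\end{equation}

\begin{lemma}[Reduction to a one-body problem]\label{lem:red}
Consider a sequence of parameters $(N,a)$ with $\ell\to0$, and normalized states with $\av H\le N/\ell$. Fix $K\ge1$, $0<\eta<1$, and $0<\delta\le\delta_0$. There is $\xi>0$, depending only on $K,\eta,\delta$, such that with $\lambda=\xi\ell$
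\[
\av H\ge\E\Big[\av{\sqrt{\varrho_Y},t_\lambda(p)\sqrt{\varrho_Y}}+\int F_{K,\eta}(\varrho_Y)\Big]-\big(C\delta+C_K\sqrt\eta+o(1)\big)\frac N\ell .
\]
\end{lemma}

\begin{proof}
The symbols $O$ and $o$ refer to the limit $\ell\to0$ at fixed $K,\eta,\delta$. Note that $a\le\ell^3$ and $N\to\infty$. By Corollary~\ref{cor:apriori},
\begin{equation}\label{eq:ap}
\av{T+V}\le CN/\ell .
\end{equation}
We split both $T$ and $W$ at the scales $r_1=\eta\ell$ and $r_2=\ell/\eta$.

\medskip\noindent\textbf{Step 1: Extreme scales of the Coulomb energy.}
Lemma~\ref{lem:UV} with $\eps=\sqrt\eta$, together with \eqref{eq:ap} and \eqref{eq:IR}, gives
\begin{equation}\label{eq:s1}
\av{W_{0,r_1}+W_{r_2,\infty}}\ge-\big(C_K\sqrt\eta+o(1)\big)N/\ell .
\end{equation}

\medskip\noindent\textbf{Step 2: Intermediate momenta.}
Let $F_r(t)=G(\tau r^{-2},\kappa r^2t)$. By Corollary~\ref{cor:coulomb} with $\eps=1$ and \eqref{eq:ap},
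\[
\av{T_{r_1,r_2}+W_{r_1,r_2}}\ge-\int_{r_1<r<r_2}\av{F_r(r^{-3}n_\alpha)}\dd\alpha-O(N).
\]
By \eqref{eq:G}, $\|F_r'\|_\infty\le\kappa r^2$ and $\|F_r''\|_\infty\le\kappa^2r^6/\tau$. We apply Lemma~\ref{lem:sample} for each $r$ and $O$. After integration against $r^{-4}\dd r\dd O$, the error is
\begin{equation}\label{eq:err}
O\big(N+\ell^{-1}+N\ell^{-1/2}\big)=o(N/\ell).
\end{equation}
By \eqref{eq:IR} and $F_r(t)\le\kappa r^2t$,
\[
\int_{r_1}^{r_2}F_r(t)\frac{\dd r}{r^4}\le\min\Big\{I_Kt^{5/4},\frac{\kappa t}{r_1}\Big\}=I_K\,t\min\{t,\rho_1\}^{1/4}.
\]
Therefore
\begin{equation}\label{eq:s2}
\av{T_{r_1,r_2}+W_{r_1,r_2}}\ge-I_K\,\E\int\varrho_Y\min\{\varrho_Y,\rho_1\}^{1/4}-o(N/\ell).
\end{equation}

\medskip\noindent\textbf{Step 3: High momenta.}
We claim that
\begin{equation}\label{eq:s3}
\av{T_{0,r_1}+V}\ge4\pi a\,\E\int\varrho_Y\min\{\varrho_Y,\rho_1\}-\big(C\delta+o(1)\big)N/\ell .
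\end{equation}
We may assume $a>0$. Since $\theta(\infty)=1$ and $\hat\zeta(0)=1$, there is $\xi'>0$, depending only on $K,\eta,\delta$, such that for $L=\xi'\ell$
\[
\big(1-\hat\zeta(Lp)\big)^2\le\theta(r_1|p|)+\delta\quad\text{for all }p .
\]
Let $M=2\lceil\rho_1L^3\rceil=O(\ell^{-1})$. Then $aM/L=O(\ell)$, so Lemma~\ref{lem:dyson} applies for small $\ell$. Define $\tilde F(t)=t^2$ for $t\le\rho_1$ and $\tilde F(t)=2\rho_1t-\rho_1^2$ for $t\ge\rho_1$. Then
\[
t\min\{t,\rho_1\}\le\tilde F(t)\le t\min\{t,2\rho_1\},\qquad\|\tilde F'\|_\infty=2\rho_1,\qquad\|\tilde F''\|_\infty=2 .
\]
Lemma~\ref{lem:dyson}, \eqref{eq:theta}, and \eqref{eq:ap} give
\[
\av{T_{0,r_1}+V}\ge4\pi a\Big\langle\int\tilde F(L^{-3}n_z)\dd z\Big\rangle-\frac{4\pi aN}{L^3}-C\delta\frac N\ell .
\]
Since $aL^{-3}=O(1)$ and $a\rho_1=O(\ell^{-1})$, Lemma~\ref{lem:sample} yields \eqref{eq:s3}, again with an error of the size \eqref{eq:err}.

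\medskip\noindent\textbf{Step 4: Low momenta.}
Since $\theta(0)=0$, we can choose $\xi$ so large that, for $\lambda=\xi\ell$,
\[
1-\theta(r_2|p|)+\delta\ge(1+\lambda^2p^2)^{-1}\quad\text{for all }p .
\]
By \eqref{eq:theta}, \eqref{eq:HO}, and \eqref{eq:ap},
\begin{equation}\label{eq:s4}
\av{T_{r_2,\infty}}\ge\E\av{\sqrt{\varrho_Y},t_\lambda(p)\sqrt{\varrho_Y}}-C\delta N/\ell .
\end{equation}
The lemma is the sum of \eqref{eq:s1}, \eqref{eq:s2}, \eqref{eq:s3}, and \eqref{eq:s4}.
\end{proof}

\section{Conclusion of the energy lower bound}\label{sec:lower}

We first record that
\begin{equation}\label{eq:sub}
E(N_1+N_2,a)\le E(N_1,a)+E(N_2,a),\qquad E(1,a)=0 .
\end{equation}
To see this, take compactly supported almost minimizers, translate one of them far away, and symmetrize the product. In particular, $E(N,a)$ is nonpositive and nonincreasing in $N$. We may thus apply Lemma~\ref{lem:red} to states with $\av H\le E(N,a)+1$. By Lemma~\ref{lem:IK} we may assume that $K$ is so large that $I_0\le I_K\le2I_0$.

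\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:1}\,(ii)]
Here $\ell=a^{1/3}$ eventually. By \eqref{eq:star} and \eqref{eq:F},
\begin{equation}\label{eq:loc}
F_{K,\eta}(t)=\frac{c_*t}{3\ell}\Big(s-4\frac{I_K}{I_0}s^{1/4}\Big),\qquad s=\frac{\min\{t,\rho_1\}}{\rho_*}.
\end{equation}
The bracket is at least $-3(I_K/I_0)^{4/3}$. Dropping the kinetic term in Lemma~\ref{lem:red}, we find
\[
\liminf\frac{a^{1/3}E(N,a)}N\ge-\Big(\frac{I_K}{I_0}\Big)^{4/3}c_*-C\delta-C_K\sqrt\eta .
\]
We let $\delta\to0$, then $\eta\to0$, and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:1}\,(i)]
Now $N^{-2/5}\le\ell\le C_\gamma N^{-2/5}$. Write $F=F_{K,\eta}$, $\phi=\sqrt{\varrho_Y}$, and $\psi=(1+\lambda^2p^2)^{-1}\phi\ge0$. Then $\|\psi\|_2^2\le\|\phi\|_2^2\le N$ and
\[
\av{\phi,t_\lambda(p)\phi}=\|\nabla\psi\|_2^2+\lambda^{-2}\|\phi-\psi\|_2^2 .
\]
The function $F$ has a Lipschitz constant $L_F=O(\ell^{-1})$. Hence
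\[
\int|F(\phi^2)-F(\psi^2)|\le2L_F\sqrt N\|\phi-\psi\|_2\le\lambda^{-2}\|\phi-\psi\|_2^2+\lambda^2L_F^2N,
\]
and the last term is $O(N)$. It therefore remains to bound $\|\nabla\psi\|_2^2+\int F(\psi^2)$ from below.

Since $F(t)\ge-2I_0t^{5/4}$, this quantity is nonnegative by \eqref{eq:GN} unless $\|\nabla\psi\|_2^2\le CN^{7/5}$. In that case \eqref{eq:GN} and Sobolev's inequality give $\int\psi^{5/2}\le CN^{7/5}$ and $\int\psi^6\le CN^{21/5}$. We use
\[
t\min\{t,\rho_1\}\ge t^2-t^3/\rho_1\qquad\text{and}\qquad a/\rho_1\le C_K\eta^4\ell^7\le C_{K,\gamma}\eta^4N^{-14/5},
\]
and obtain
\[
\|\nabla\psi\|_2^2+\int F(\psi^2)\ge\cE_a(\psi)-\big(C(I_K-I_0)+C_{K,\gamma}\eta^4\big)N^{7/5}.
\]
In both cases, \eqref{eq:scaling}, the continuity of $e<0$, and Lemma~\ref{lem:red} imply
\[
\liminf\frac{E(N,a)}{N^{7/5}}\ge e(\gamma)-C(I_K-I_0)-C\delta-C_{K,\gamma}\sqrt\eta .
\]
We take the limits in the same order as before.
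\end{proof}

\section{Energy upper bound}\label{sec:upper}

We start with case (i), so that $a=O(N^{-6/5})$. Fix $\eps>0$ and $0\le\varphi\in C_c^\infty(\R^3)$ with $\|\varphi\|_2<1$. Put $\Phi(x)=N^{4/5}\varphi(N^{1/5}x)$. The infimum of $\cE_\gamma$ over such $\varphi$ is $e(\gamma)$, and $\cE_a(\Phi)=N^{7/5}(\cE_\gamma(\varphi)+o(1))$. It thus suffices to prove
\begin{equation}\label{eq:goal}
E(N,a)\le\cE_a(\Phi)+\eps N^{7/5}+\eps a\int\Phi^4+o(N^{7/5}).
\end{equation}
In the proof of \eqref{eq:goal}, constants may depend on $\varphi$, $\eps$, and $\gamma$. We extend $T,W,V,H$ to the bosonic Fock space over $L^2(\R^3\times\{\pm1\})$, with number operator $\cN$ and annihilation operators $b_{x,\pm}$. Following \cite{LS04,So}, we introduce the two commuting fields
\[
c_x=\frac{b_{x,+}+b_{x,-}}{\sqrt2},\qquad d_x=\frac{b_{x,+}-b_{x,-}}{\sqrt2}.
\]
The particle density is $c_x^*c_x+d_x^*d_x$, and the charge density is $c_x^*d_x+d_x^*c_x$.

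\subsection{The Bogoliubov state}
Cover the support of $\Phi$ by $O(1)$ disjoint cubes of side $hN^{-1/5}$, where $h>0$ is small and fixed. In each cube take the normalized products of sines that diagonalize the Dirichlet Laplacian, and keep those whose eigenvalue $k^2$ satisfies
\[
h\le N^{-2/5}k\le h^{-1}.
\]
Extended by zero, they form a real orthonormal family $(w_\nu)\subset H^1(\R^3)$ with $O(N^{3/5})$ elements, and
\[
|w_\nu|\le CN^{3/10},\qquad|\nabla w_\nu|\le CN^{2/5+3/10}.
\]
Let $k_\nu^2$ be the eigenvalue of $w_\nu$, and let $\rho_\nu$ be the infimum of $\Phi^2$ over its cube. Put $g_\nu=4\pi\rho_\nu/k_\nu^2$, and define $s_\nu\in[0,C]$ by $e^{4s_\nu}=1+2g_\nu/k_\nu^2$.

Let $\Xi$ be the product of the coherent state of the $c$-field with $c_x\Xi=\Phi(x)\Xi$ and the squeezed vacuum of the $d$-field with
\begin{align*}
\av{d_x^*d_y}_\Xi&=\sum_\nu\sinh^2(s_\nu)\,w_\nu(x)w_\nu(y),\\
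\av{d_xd_y}_\Xi&=-\sum_\nu\sinh(s_\nu)\cosh(s_\nu)\,w_\nu(x)w_\nu(y).
\end{align*}
Then
\begin{equation}\label{eq:number}
\av\cN_\Xi=N\|\varphi\|_2^2+O(N^{3/5}),\qquad\av{\cN^2}_\Xi-\av\cN_\Xi^2=O(N).
\end{equation}
The normal-ordered product of the charge densities at $x$ and $y$ has the expectation
\begin{equation}\label{eq:charge}
\Phi(x)\Phi(y)\sum_\nu(e^{-2s_\nu}-1)\,w_\nu(x)w_\nu(y).
\end{equation}
By the duality of $\dot H^{-1}$ and $\dot H^1$,
\[
\iint\frac{(\Phi w_\nu)(x)(\Phi w_\nu)(y)}{|x-y|}\dd x\dd y\ge4\pi\frac{(\int\Phi w_\nu^2)^2}{\|\nabla w_\nu\|_2^2}\ge g_\nu .
\]
Since $e^{-2s_\nu}\le1$, we obtain
\begin{align*}
\av{T+W}_\Xi&\le\|\nabla\Phi\|_2^2+\sum_\nu\Big(k_\nu^2\sinh^2s_\nu+\frac{g_\nu}2(e^{-2s_\nu}-1)\Big)\\
&=\|\nabla\Phi\|_2^2-\frac12\sum_\nu G(k_\nu^2,g_\nu).
\end{align*}
In each cube, the last sum is a Riemann sum in the variable $N^{-2/5}k$ with mesh $O(N^{-1/5})$. After division by $N^{7/5}$, it converges to the corresponding integral \eqref{eq:Foldy} over the shell $h\le|k|\le h^{-1}$, at the rescaled density, times the rescaled volume $h^3$. Hence we can fix $h$ so small that, for large $N$,
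\begin{equation}\label{eq:bog}
\av{T+W}_\Xi\le\|\nabla\Phi\|_2^2-I_0\int\Phi^{5/2}+\eps N^{7/5}.
\end{equation}

We also need the pair densities
\[
D_0(x,y)=\sum_{e,e'}\|b_{x,e}b_{y,e'}\Xi\|^2,\qquad D_1(x,y)=\sum_{e,e'}\|\nabla_xb_{x,e}b_{y,e'}\Xi\|^2 .
\]
They vanish unless $x$ and $y$ lie in a set of volume $O(N^{-3/5})$. We have $\Phi^2\le CN^{8/5}$ and $|\nabla\Phi|^2\le CN^2$. The two-point functions of the $d$-field are $O(N^{6/5})$, and a gradient in either variable costs a factor $CN^{2/5}$. Wick's rule therefore gives
\begin{equation}\label{eq:pair}
D_0(x,y)\le\Phi(x)^2\Phi(y)^2+CN^{14/5}\le CN^{16/5},\qquad D_1(x,y)\le CN^{18/5}.
\end{equation}

\subsection{Short-range correlations}
Choose an even function $0\le f\le1$ such that $1-f\in H^1(\R^3)$ is supported in some ball $B(0,R)$ and
\[
\int\big(2|\nabla f|^2+vf^2\big)\le8\pi+2\eps .
\]
It is obtained from an almost minimizer for $b(v)$ by truncation to $[0,1]$, a cut-off at infinity, and symmetrization. In each sector of the Fock space define
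\[
J=\min_{i<j}f\Big(\frac{x_i-x_j}a\Big),
\]
with $J=1$ if $a=0$ or if there are fewer than two particles. This is a variant of Dyson's nearest-neighbor ansatz \cite{Dy57}. Our trial state is $J\Xi$. By \eqref{eq:pair},
\begin{equation}\label{eq:norm}
\av{1-J^2}_\Xi\le\iint_{|x-y|\le Ra}D_0\le CN^{13/5}a^3\le CN^{-1}.
\end{equation}

Almost everywhere, the gradient of $J$ equals that of a single factor attaining the minimum. Hence, by \eqref{eq:pair} and Young's inequality,
\begin{align}
\sum_i\|(\nabla_iJ)\Xi\|^2+\av{J\Xi,VJ\Xi}&\le\frac1{2a^2}\iint D_0(x,y)\big(2|\nabla f|^2+vf^2\big)\Big(\frac{x-y}a\Big)\dd x\dd y\notag\\
&\le(4\pi+\eps)a\int\Phi^4+O(N).\label{eq:rep}
\end{align}
The right side is $O(N^{7/5})$. Moreover, $\nabla_iJ$ vanishes unless another particle lies within distance $Ra$ of $x_i$. The cross term in $\sum_i\|J\nabla_i\Xi+(\nabla_iJ)\Xi\|^2$ is therefore bounded by
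\begin{equation}\label{eq:cross}
CN^{7/10}\Big(\iint_{|x-y|\le Ra}D_1\Big)^{1/2}\le CN^{7/10}(N^3a^3)^{1/2}\le CN^{2/5}.
\end{equation}

To treat the Coulomb energy, recall that $(1-e^{-|x|/r})/|x|$ is positive definite and equals $1/r$ at the origin. Thus
\[
-W\le\frac\cN{2r}+\sum_{i<j}\frac{e^{-|x_i-x_j|/r}}{|x_i-x_j|}.
\]
By \eqref{eq:number}, \eqref{eq:norm}, and the Cauchy--Schwarz inequality, $\av{(1-J^2)\cN}_\Xi\le CN^{1/2}$. With $r=N^{-7/10}$ and \eqref{eq:pair}, we get
\begin{equation}\label{eq:W}
\av{J\Xi,WJ\Xi}-\av W_\Xi=-\av{(1-J^2)W}_\Xi\le Cr^{-1}N^{1/2}+CN^{13/5}r^2\le CN^{6/5}.
\end{equation}
Collecting \eqref{eq:bog} and \eqref{eq:rep}--\eqref{eq:W}, and using $J\le1$, we see that $\av{J\Xi,HJ\Xi}$ is bounded by the right side of \eqref{eq:goal}.

\subsection{Conclusion of the proofs of Theorem~\ref{thm:1} and Corollary~\ref{cor:1}}
By \eqref{eq:sub}, $E(n,a)\ge E(N,a)$ for $n\le N$. By Corollary~\ref{cor:apriori}, $E(n,a)\ge E(n,0)\ge-Cn^{7/5}$ for $n>N$. Since $E(N,a)\le0$ and $\|J\Xi\|\le1$, it follows that
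\begin{equation}\label{eq:sector}
\av{J\Xi,HJ\Xi}\ge E(N,a)-C\av{\cN^{7/5}\1(\cN>N)}_\Xi .
\end{equation}
As $\|\varphi\|_2<1$, \eqref{eq:number} and Chebyshev's inequality give $\av{\1(\cN>N)}_\Xi\le C/N$. By H\"older's inequality, the last term in \eqref{eq:sector} is $O(N^{7/5-3/10})$. This proves \eqref{eq:goal}, and hence case (i).

In case (ii), fix $\gamma>0$ and put $N_1=\lfloor(\gamma/a)^{5/6}\rfloor$. Then $N_1\to\infty$, $aN_1^{6/5}\to\gamma$, and $N/N_1\to\infty$. By \eqref{eq:sub}, $E(N,a)\le\lfloor N/N_1\rfloor E(N_1,a)$. Case (i) therefore gives
\[
\limsup a^{1/3}N^{-1}E(N,a)\le\gamma^{1/3}e(\gamma).
\]
We let $\gamma\to\infty$ and use \eqref{eq:large}. This completes the proof of Theorem~\ref{thm:1}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:1}]
By \eqref{eq:sub} and Fekete's lemma, the limit exists and equals the infimum. It is finite for small $a$ by Corollary~\ref{cor:apriori}. Choose $N(a)\ge1/a$ such that $|E(N(a),a)/N(a)-e_\infty(a)|\le1$, and apply Theorem~\ref{thm:1}\,(ii).
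\end{proof}

\begin{proof}[Proof of Remark~\ref{rem:neutral}]
Only the upper bound needs an argument. The energy with prescribed numbers $(N_+,N_-)$ of positive and negative charges is subadditive, and nonincreasing in both numbers, as in \eqref{eq:sub}. In the state $\Xi$ the total charge has mean zero, and its second moment is at most $\av\cN_\Xi$ by \eqref{eq:charge}. Hence the event $\max\{\cN_+,\cN_-\}>N/2$ has probability $O(1/N)$, and we use it in \eqref{eq:sector} in place of $\cN>N$. In case (ii) we take $N_1$ even.
\end{proof}

\section{Saturation of the density}\label{sec:density}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
We may assume $\eps<1$ and $\ell=a^{1/3}$. Choose a smooth function $0\le\chi\le1$ with $\chi(s)=0$ for $|s-1|\le\eps/2$ and $\chi(s)=1$ for $|s-1|\ge\eps$. Put $F_\chi(t)=t\chi(t/\rho_*)$. It suffices to prove that $\av{\int F_\chi(\rho_r)}=o(N)$.

The function $s-4s^{1/4}+3$ is nonnegative, vanishes only at $s=1$, and grows linearly. Hence there is $c_\eps>0$ such that, whenever $I_0\le I_K\le2I_0$,
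\[
s-4\frac{I_K}{I_0}s^{1/4}\ge-3+c_\eps\chi(s)-C(I_K-I_0)\quad\text{for all }s\ge0 .
\]
If $\eta$ is small, depending on $K$, then $\rho_1\ge2\rho_*$, and so $\chi(\min\{t,\rho_1\}/\rho_*)=\chi(t/\rho_*)$. By \eqref{eq:loc},
\[
\ell F_{K,\eta}(t)\ge-c_*t+\frac{c_*c_\eps}3F_\chi(t)-C(I_K-I_0)t .
\]
By Theorem~\ref{thm:1}, $\ell\av H/N\to-c_*$. Lemma~\ref{lem:red} therefore implies
\[
\frac{c_*c_\eps}3\limsup\frac1N\E\int F_\chi(\varrho_Y)\le C(I_K-I_0)+C\delta+C_K\sqrt\eta .
\]
The left side does not depend on $\delta,\eta,K$, so it vanishes.

Finally, $\|F_\chi'\|_\infty\le C_\eps$ and $\|F_\chi''\|_\infty\le C_\eps/\rho_*$. By Lemma~\ref{lem:sample} and \eqref{eq:ap},
\[
\frac1N\Big|\Big\langle\int F_\chi(\rho_r)\Big\rangle-\E\int F_\chi(\varrho_Y)\Big|\le C_\eps\Big(\frac{a^{4/3}}{r^3}+\frac1N+\frac r{a^{1/6}}\Big),
\]
which tends to zero by our assumption on $r$.
\end{proof}

\begin{thebibliography}{99}

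\bibitem{BH} F.~G.~S.~L. Brand\~ao and A.~W. Harrow, \emph{Quantum de Finetti theorems under local measurements with applications}, Commun. Math. Phys. 353 (2017), 469--506.

\bibitem{CLY} J.~G. Conlon, E.~H. Lieb, and H.-T. Yau, \emph{The $N^{7/5}$ law for charged bosons}, Commun. Math. Phys. 116 (1988), 417--448.

\bibitem{Dy57} F.~J. Dyson, \emph{Ground-state energy of a hard-sphere gas}, Phys. Rev. 106 (1957), 20--26.

\bibitem{Dy67} F.~J. Dyson, \emph{Ground-state energy of a finite system of charged particles}, J. Math. Phys. 8 (1967), 1538--1545.

\bibitem{DL} F.~J. Dyson and A.~Lenard, \emph{Stability of matter I, II}, J. Math. Phys. 8 (1967), 423--434, and 9 (1968), 698--711.

\bibitem{FL} C.~Fefferman and R.~de la Llave, \emph{Relativistic stability of matter I}, Rev. Mat. Iberoamericana 2 (1986), 119--213.

\bibitem{FR} M.~E. Fisher and D.~Ruelle, \emph{The stability of many-particle systems}, J. Math. Phys. 7 (1966), 260--270.

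\bibitem{Fo} L.~L. Foldy, \emph{Charged boson gas}, Phys. Rev. 124 (1961), 649--651.

\bibitem{HO} M.~Hoffmann-Ostenhof and T.~Hoffmann-Ostenhof, \emph{``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules}, Phys. Rev. A 16 (1977), 1782--1785.

\bibitem{LSS} E.~H. Lieb, R.~Seiringer, and J.~P. Solovej, \emph{Ground-state energy of the low-density Fermi gas}, Phys. Rev. A 71 (2005), 053605.

\bibitem{LS01} E.~H. Lieb and J.~P. Solovej, \emph{Ground state energy of the one-component charged Bose gas}, Commun. Math. Phys. 217 (2001), 127--163.

\bibitem{LS04} E.~H. Lieb and J.~P. Solovej, \emph{Ground state energy of the two-component charged Bose gas}, Commun. Math. Phys. 252 (2004), 485--534.

\bibitem{LT} E.~H. Lieb and W.~E. Thirring, \emph{Bound for the kinetic energy of fermions which proves the stability of matter}, Phys. Rev. Lett. 35 (1975), 687--689.

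\bibitem{LY} E.~H. Lieb and J.~Yngvason, \emph{Ground state energy of the low density Bose gas}, Phys. Rev. Lett. 80 (1998), 2504--2507.

\bibitem{LPS} D.~Lundholm, F.~Portmann, and J.~P. Solovej, \emph{Lieb--Thirring bounds for interacting Bose gases}, Commun. Math. Phys. 335 (2015), 1019--1056.

\bibitem{NRT} P.~T. Nam, J.~Ricaud, and A.~Triay, \emph{The condensation of a trapped dilute Bose gas with three-body interactions}, Probab. Math. Phys. 4 (2023), 91--149; arXiv:2110.08195.

\bibitem{Ons} L.~Onsager, \emph{Electrostatic interaction of molecules}, J. Phys. Chem. 43 (1939), 189--196.

\bibitem{Pe} D.~S. Petrov, \emph{Quantum mechanical stabilization of a collapsing Bose--Bose mixture}, Phys. Rev. Lett. 115 (2015), 155302.

\bibitem{PS} L.~Pitaevskii and S.~Stringari, \emph{Uncertainty principle, quantum fluctuations, and broken symmetries}, J. Low Temp. Phys. 85 (1991), 377--388.

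\bibitem{So} J.~P. Solovej, \emph{Upper bounds to the ground state energies of the one- and two-component charged Bose gases}, Commun. Math. Phys. 266 (2006), 797--818.

\bibitem{TV} A.~Triay and F.~L.~A. Visconti, \emph{Stability of attractive 3D Bose gases with repulsive three-body interactions}, arXiv:2610.37565.

\end{thebibliography}

\end{document}
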